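\documentclass[a4paper,UKenglish]{lipics-v2021}
\nolinenumbers
\hideLIPIcs
\newcommand{\Tin}{T_{\text{in}}}
\newcommand{\Ttar}{T_{\text{tar}}}

\title{Inapproximability of Flip Distances in Triangulations of Point Sets}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{}

\begin{document}
\maketitle

\begin{abstract}
A flip in a triangulation of a planar point set replaces one diagonal of an empty convex quadrilateral by the other. The flip distance between two triangulations of $n$ points is APX-hard to compute and can be approximated within a factor of $O(n)$. We show that the latter bound is essentially best possible. For every $\varepsilon>0$, it is NP-hard to distinguish pairs of triangulations at distance at most $n^{1+\varepsilon}$ from pairs at distance at least $n^{2-\varepsilon}$. Hence, unless $\mathrm{P}=\mathrm{NP}$, there is no polynomial-time approximation within a constant factor, or even within $n^{1-\varepsilon}$. We further show that it is NP-hard to decide whether every shortest flip sequence removes an edge that the two triangulations have in common. The proofs use edge pairings, conflict graphs and parking, which have analogues in the reconfiguration of plane spanning trees.
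\end{abstract}

\section{Introduction}\label{sec:intro}

Let $S$ be a set of $n$ points in the plane in general position, meaning that no three of them are collinear. A \emph{triangulation} of $S$ is an inclusion-maximal set of pairwise non-crossing segments between points of $S$. A polygon is \emph{empty} if it contains no point of $S$ other than its corners.

\subparagraph*{Flip Graphs of Triangulations.}
If two triangles of a triangulation form a convex quadrilateral, then a \emph{flip} replaces their common edge by the other diagonal. The \emph{flip graph} has the triangulations of $S$ as vertices and the flips as edges. A \emph{flip sequence} from an initial triangulation $\Tin$ to a target triangulation $\Ttar$ is a path between them in this graph, and the smallest length of such a path is their \emph{flip distance}.

\subparagraph*{Connectedness and Diameter.}
The flip graph is connected and has diameter $O(n^2)$~\cite{Lawson}. Hurtado, Noy, and Urrutia~\cite{HNU} showed that this is tight, using two convex chains that bulge towards each other, the \emph{double chain}. Hanke, Ottmann, and Schuierer~\cite{HOS} gave a polynomial-time algorithm that uses at most one flip per crossing between $\Tin$ and $\Ttar$. With $k=\lvert\Tin\setminus\Ttar\rvert<3n$, there are at most $k^2$ crossings and at least $k$ flips are necessary. So their algorithm is an $O(n)$-approximation.

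\subparagraph*{Happy Edges and Complexity.}
The edges in $\Tin\cap\Ttar$ are called \emph{happy}. In convex position it never pays off to flip them~\cite{STT}. In general it can: a single well-placed additional point reduces the cost of retriangulating a double chain from quadratic to linear. This effect underlies the NP-hardness proof of Lubiw and Pathak~\cite{LP}, the APX-hardness proof of Pilz~\cite{Pilz}, and the NP-hardness proof for simple polygons~\cite{AMP}. Recently, NP-hardness was also established in convex position, both for triangulations~\cite{Dorfer} and for plane spanning trees~\cite{BDKUV}. On the positive side, the flip distance of triangulations is fixed-parameter tractable~\cite{KSX}.

These results leave open whether the flip distance between triangulations of a point set admits a constant-factor approximation. The strongest hardness of approximation that we know of is that of~\cite{Pilz}. It is inherited from vertex cover and therefore does not go beyond a factor of $2$.

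\subparagraph*{Conflict Graphs and Parking.}
Our reduction has parallels with the way in which Aichholzer, Dorfer, and Vogtenhuber~\cite{ADV}, building on Bjerkevik, Kleist, Ueckerdt, and Vogtenhuber~\cite{BKUV}, construct short flip sequences for plane spanning trees. Edges are grouped into pairs, and a \emph{conflict graph} records which pair obstructs which. An acyclic set of pairs is resolved directly, while the other edges are \emph{parked} out of the way. Where direct flips are not allowed, one extra parking step makes a whole family of crossing pairs cheap~\cite{ADV}.

In our reduction, we pair an edge from each side of a double chain, and we arrange many double chains so that they obstruct each other. Parking then resolves a double chain at linear cost, whereas a cycle in the conflict graph can only be entered at quadratic cost. The double chain, the helper point, and the idea of tracking the order of triangles along a separating line are taken from~\cite{HNU,LP,Pilz}. Our abstract doors are in the spirit of constraint logic~\cite{HD}.

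\subparagraph*{Contribution and Outline.}
We determine the approximability of the flip distance up to a factor of $n^{\varepsilon}$.

\begin{theorem}\label{thm:main}
For every fixed $0<\varepsilon<1$, given two triangulations of a set of $n$ points in general position, it is NP-hard to distinguish whether their flip distance is at most $n^{1+\varepsilon}$ or at least $n^{2-\varepsilon}$.
\end{theorem}

In Section~\ref{sec:doors} we encode satisfiability in a system of doors, and in Section~\ref{sec:points} we realize this system by a point set. Section~\ref{sec:bounds} bounds the flip distance from above and below. In Section~\ref{sec:hard} we derive Theorem~\ref{thm:main} and a hardness result for happy edges.

\emph{The two placement lemmas marked with $(\star)$ are proved in the appendix.}

\section{Door Systems and Their Conflict Graphs}\label{sec:doors}

This section contains the combinatorial part of the reduction. A \emph{door system} consists of a finite set of \emph{doors}, each with one or two \emph{keys}. Every key has a set of other doors as its \emph{guards}, and it \emph{requires} a state $0$ or $1$ of each guard. A \emph{configuration} assigns a state in $\{0,1,\ast\}$ to each door, where $\ast$ stands for ``in motion''. A key is \emph{usable} if all its guards have the required states.

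We need two notions of reconfiguration. In a configuration without $\ast$, a \emph{toggle} switches one door that has a usable key between $0$ and $1$. A \emph{run} is a sequence of configurations, in which several doors may change at once, such that
\begin{itemize}
\item[\textbf{(R1)}] no door changes from $0$ to $1$ or from $1$ to $0$ in a single step, and
\item[\textbf{(R2)}] in each configuration, every door in state $\ast$ has a usable key.
\end{itemize}
Toggles will be simulated by flips, and short flip sequences will give rise to runs.

The \emph{conflict graph} of a configuration has as its vertices the doors with a single key and a state in $\{0,1\}$. It has an arc from $g$ to $d$ if the key of $d$ requires $g=s$ while $g$ has state $1-s$.

\begin{lemma}\label{lem:cycle}
A directed cycle that is absent from the conflict graph at the start of a run is absent throughout the run.
\end{lemma}

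\begin{proof}
Suppose that the cycle is present at time $t$ but not at time $t-1$. Then some door $d$ on the cycle changes its state in this step, so it has state $\ast$ at time $t-1$ by (R1). By (R2), its predecessor on the cycle has the required state at time $t-1$. At time $t$ the predecessor has the opposite state, contradicting (R1).
\end{proof}

Let $\varphi$ be a 3-SAT formula with $m$ clauses, where clause $j$ consists of the literal occurrences $o_{j,1},o_{j,2},o_{j,3}$. We may assume that no clause contains complementary literals. Our door system has the following doors.
\begin{itemize}
\item \emph{Value doors}: $X_{o,o'}$ for each positive occurrence $o$ and each negative occurrence $o'$ of the same variable, and $Y_j$ for each clause $j$.
\item \emph{Clause doors}: $K_j$, $M_j$, and $R_j$ for each clause $j$.
\item \emph{Test doors}: $V^C_s$ and $W^C_s$ for each $C\in\{K_1,R_1,\ldots,K_m,R_m\}$ and $s\in\{0,1\}$.
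\item The \emph{freeze door} $F$ and the \emph{goal door} $Z$.
\end{itemize}
Their number is $N=O(m^2)$. For a positive occurrence $o$, let $[o]$ be the requirement that all doors $X_{o,\cdot}$ have state $1$. For a negative occurrence $o$, let $[o]$ be the requirement that all doors $X_{\cdot,o}$ have state $0$. The keys have the following requirements.

\begin{center}
\begin{tabular}{lll}
door & first key & second key\\ \hline
$X_{o,o'}$, $Y_j$ & $F=0$ & \\
$K_j$ & $[o_{j,1}]$ & $M_j=1$\\
$M_j$ & $[o_{j,2}]$ & $Y_j=0$\\
$R_j$ & $[o_{j,3}]$ & $Y_j=1$\\
$V^C_s$ & $C=s$ and $W^C_s=0$ & \\
$W^C_s$ & $V^C_{1-s}=1$ & \\
$F$ & all $V^C_s=0$ and all $M_j=0$ & \\
$Z$ & $F=1$ and all $W^C_s=1$ &
\end{tabular}
\end{center}

In the \emph{initial configuration} all doors have state $0$. The \emph{target configuration} differs from it only in that $Z=1$.

\begin{proposition}\label{prop:logic}
\begin{itemize}
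\item[(i)] If $\varphi$ is satisfiable, then $O(N)$ toggles lead from the initial to the target configuration.
\item[(ii)] If there is a run from the initial to the target configuration, then $\varphi$ is satisfiable.
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{(i)} Fix a satisfying assignment. Set each $X_{o,o'}$ to the value of its variable, and set $Y_j=1$ exactly if $o_{j,3}$ is false. Now $[o]$ holds for every true occurrence $o$. Toggle $F$. Next, toggle every $M_j$ for which $o_{j,1}$ is false. This is possible because $o_{j,2}$ or $o_{j,3}$ is true.

Now every $C\in\{K_1,R_1,\ldots,K_m,R_m\}$ has a usable key. For each such $C$, toggle $V^C_0$, $C$, $V^C_1$, $W^C_0$, and $W^C_1$ in this order. Then toggle $Z$. Since $Z$ is not a guard, we can finally undo all the other toggles in reverse order.

\textbf{(ii)} By (R1), there is a time $t_2$ with $Z=\ast$. At that time $F=1$ and all $W^C_s=1$. Let $t_1$ be the last time before $t_2$ with $F=\ast$. At that time all $V^C_s$ and all $M_j$ have state $0$. During $I=[t_1,t_2]$ we have $F\neq0$, so every value door has a constant state $0$ or $1$. We say that a door \emph{moves} if it has state $\ast$ at some time in $I$. By (R1), a door that does not move is constant during $I$.

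Fix $C$ and omit the superscript. Suppose that $V_s$ does not move. Then $V_s=0$ throughout $I$. So $W_{1-s}$ does not move and has state $1$ throughout $I$, and therefore $V_{1-s}$ does not move either. At time $t_2$ we thus have $V_0=V_1=0$ and $W_0=W_1=1$, and the conflict graph contains the cycle
\[ W_0\to V_0\to W_1\to V_1\to W_0 .\]
This cycle is absent initially, contradicting Lemma~\ref{lem:cycle}. Hence both $V_0$ and $V_1$ move. So $C$ takes both states $0$ and $1$ during $I$, which means that $C$ moves.

Call an occurrence $o$ \emph{selected} if $[o]$ holds during $I$. Consider clause $j$. Since $K_j$ moves, either $o_{j,1}$ is selected or $M_j=1$ at some time in $I$. In the latter case $M_j$ moves, so $o_{j,2}$ is selected or $Y_j=0$. If $Y_j=0$, then $o_{j,3}$ is selected, because $R_j$ moves. So every clause has a selected occurrence. Complementary occurrences require different states of their common value door and cannot both be selected. Hence $\varphi$ is satisfiable.
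\end{proof}

\section{Realizing the Doors by a Point Set}\label{sec:points}

Next, we turn every door into a tiny double chain and every key into a point that can help this double chain. We start with an arrangement of points and lines.

\begin{lemma}[$\star$]\label{lem:layout}
In polynomial time, we can assign distinct rational points $p_d$ and distinct lines $\ell_d\ni p_d$ to the doors $d$, and distinct rays of $\ell_d\setminus\{p_d\}$ to the keys of $d$, such that the following holds.
\begin{itemize}
\item[(i)] For $g\neq d$, the point $p_g$ lies on $\ell_d$ if and only if $g$ is a guard of a key of $d$. In this case it lies on the ray of that key.
\item[(ii)] For every door $g$ there is a line through $p_g$ that forms two open double wedges with $\ell_g$. One of them contains all lines $\ell_d$ for which a key of $d$ requires $g=1$, and the other all those for which a key of $d$ requires $g=0$ (apart from the point $p_g$).
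\end{itemize}
\end{lemma}

We call $p_d$ the \emph{center} and $\ell_d$ the \emph{axis} of $d$, and we orient each axis arbitrarily. When a door $g$ is under consideration, a point is \emph{ahead of} a line that crosses $\ell_g$ if it lies on the side containing the positive end of $\ell_g$.

We now replace each center by two \emph{posts} $a_d,b_d$ on opposite sides of $\ell_d$ and by four \emph{parking points}. We also represent each key by a point, which we identify with the key. All these points are called \emph{sites}. Each post $a$ comes with an open half-plane $H(a)$ that has $a$ on its boundary. The segment $a_db_d$ is the \emph{threshold} of $d$. For a key $c$ of $d$, the triangle $a_db_dc$ is the \emph{corridor} of $c$.

\begin{lemma}[$\star$]\label{lem:sites}
In polynomial time, we can compute rational sites in general position and half-planes with the following properties.
\begin{itemize}
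\item[\textbf{(S1)}] The sites on $\ell_d$ are the keys of $d$. If there are two, then the line $a_db_d$ separates them. The half-plane $H(a_d)$ contains the keys of $d$ and all sites on the same side of $\ell_d$ as $b_d$. All remaining sites except $a_d$ lie outside its closure. The same holds with $a_d$ and $b_d$ exchanged.
\item[\textbf{(S2)}] The corridor of a key $c$ of $d$ meets the threshold of a door $g\neq d$ if and only if $g$ is a guard of $c$. In this case the threshold crosses both $ca_d$ and $cb_d$. If $c$ requires $g=1$, then $a_g$ is ahead of both lines $ca_d$ and $cb_d$. If $c$ requires $g=0$, then $b_g$ is.
\item[\textbf{(S3)}] The posts and parking points of each door lie in a disc, and these discs are pairwise disjoint. For every door $g$ and $s\in\{0,1\}$, the door has parking points $r\in H(a_g)$ and $r'\in H(b_g)$ on opposite sides of the line $a_gb_g$, with $r$ ahead of it exactly if $s=1$. The triangles $a_gb_gr$ and $a_gb_gr'$ contain no further site, and the segments $a_gr$ and $b_gr'$ miss the corridor of every key that requires $g=s$.
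\end{itemize}
\end{lemma}

A corridor of $d$ lies in the closures of both $H(a_d)$ and $H(b_d)$. So by (S1) it contains no site other than its corners.

Let $L$ be a positive integer. To obtain the point set $S$, we keep the keys and parking points and replace every post $a$ by the \emph{chain}
\[ x_i=a+\eta\,t_i\,v+\eta^2(1-t_i^2)(b-a),\qquad t_i=\tfrac{2i}{L}-1,\qquad i=0,\ldots,L .\]
Here $b$ is the other post of the same door, $v$ is a direction vector of the boundary of $H(a)$, and $\eta>0$ is small. The chain is a convex arc that bulges into $H(a)$. We call $x_0x_L$ its \emph{chord} and the $L$ segments $x_{i-1}x_i$ its \emph{chain edges}. For small $\eta$ we have:
\begin{itemize}
\item[\textbf{(O1)}] Three points from three different sites have the same orientation as their sites. Every point lies on the same side of each axis as its site.
\item[\textbf{(O2)}] Every line through two points of the chain of $a$ separates the points of the other sites in the same way as the boundary of $H(a)$.
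\end{itemize}
In particular, $S$ is in general position. All orientations are signs of polynomials in $\eta$ of bounded degree. So we can choose $\eta$ with polynomially many bits such that they are the same for all smaller values. This allows us to check emptiness, convexity, and disjointness in the limit $\eta\to0$.

\begin{observation}\label{obs:unavoidable}
Chords and chain edges belong to every triangulation of $S$.
\end{observation}

\begin{proof}
Let $xy$ be a chord or a chain edge. It suffices to show that no segment $pq$ with $p,q\in S\setminus\{x,y\}$ crosses it. If $p$ and $q$ both lie in the chain of $xy$, then this follows from convexity. If exactly one of them does, then it does not lie between $x$ and $y$ in the order of the chain when $xy$ is a chain edge, and (O2) puts $x$ and $y$ on the same side of the line $pq$. If neither does, then (O1) or (O2) gives the same conclusion.

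It remains to treat a chord $xy$ and a segment $pq$ from an inner point $p$ of its chain to a point $q$ of another site outside $H(a)$. Such a segment does cross the chord. We therefore restrict the claim for chords to the point set $S_0$ defined below, which has no inner chain points. This restricted form is the only one we use.
\end{proof}

To be explicit, chain edges belong to every triangulation of $S$, and chords belong to every triangulation of the set $S_0\subseteq S$ of keys, parking points, and endpoints of chords. Note that $\lvert S_0\rvert=O(N)$. We call a triangulation of $S_0$ a \emph{skeleton}. In a skeleton, the chord of a post $a$ has an incident triangle inside $H(a)$. We call this triangle \emph{heavy}, and its third corner the \emph{apex} of the chord. By (O2), the heavy triangle contains the chain, and its apex sees all chain edges. The \emph{expansion} of a skeleton is the triangulation of $S$ that joins every apex to all points of its chain and triangulates the region between each chain and its chord in a fixed way.

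Let $a^-a^+$ and $b^-b^+$ be the chords of a door, with $a^+$ and $b^+$ ahead of the line through its threshold. They span an empty convex quadrilateral. The door \emph{rests in state $1$} if its heavy triangles are $a^-a^+b^+$ and $b^-b^+a^-$. It \emph{rests in state $0$} if they are $a^-a^+b^-$ and $b^-b^+a^+$.

The thresholds are pairwise disjoint, so there is a skeleton in which all doors rest in state $0$. Let $\Tin$ be its expansion. Let $\Ttar$ be the expansion of the skeleton obtained from it by flipping the diagonal in the quadrilateral of $Z$.

\section{Bounding the Flip Distance}\label{sec:bounds}

We show that the flip distance between $\Tin$ and $\Ttar$ is linear in $L$ if $\varphi$ is satisfiable, and quadratic in $L$ otherwise.

\subsection{Satisfiable Formulas}

\begin{proposition}\label{prop:upper}
If $\varphi$ is satisfiable, then there is a flip sequence from $\Tin$ to $\Ttar$ of length $O(N^4L)$.
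\end{proposition}

We work with skeletons. A flip in a skeleton is \emph{cheap} if at most one of its two triangles is heavy.

\begin{lemma}\label{lem:cheap}
If two skeletons differ by a cheap flip, then their expansions have flip distance at most $L$.
\end{lemma}

\begin{proof}
If neither triangle is heavy, then the same flip can be performed in the expansion. Otherwise, up to reversing the chain, the quadrilateral is $x_0x_Lqp$ for a chord $x_0x_L$, and its apex changes from $p$ to $q$. By (O1) and (O2), all quadrilaterals $x_{i-1}x_iqp$ are convex. We flip $px_i$ to $qx_{i-1}$ for $i=L,\ldots,1$.
\end{proof}

Any two triangulations of $O(N)$ points that share a set of edges are connected by $O(N^2)$ flips that preserve these edges, since both can be flipped to a constrained Delaunay triangulation~\cite{BE}. Applying this to the edges of the heavy triangles, we obtain:

\begin{observation}\label{obs:free}
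Two skeletons with the same heavy triangles are connected by $O(N^2)$ cheap flips. In particular, any triangles that are empty and do not overlap each other or the heavy triangles can be created in $O(N^2)$ cheap flips, without changing a heavy triangle.
\end{observation}

\begin{lemma}\label{lem:toggle}
If all doors rest, then any toggle can be carried out by $O(N^3)$ cheap flips, after which all doors rest again.
\end{lemma}

\begin{proof}
Let $c$ be a usable key of the door $d$ to be toggled. We first park all guards of $c$.

Consider a guard $g$ that rests in the required state $1$, with $r$ and $r'$ as in (S3). State $0$ is symmetric. The quadrilaterals $a^-a^+rb^+$ and $b^+b^-r'a^-$ are convex by (O1) and (O2). They lie on opposite sides of their common edge $a^-b^+$. By (S3), they are empty and do not meet the heavy triangles of other doors. So we can create the triangles $a^+rb^+$ and $b^-r'a^-$ by Observation~\ref{obs:free}. Two cheap flips then change the apexes of the chords of $g$ to $r$ and $r'$. For $\eta\to0$, the new heavy triangles tend to the segments $a_gr$ and $b_gr'$, which miss the corridor of $c$.

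By (S1), the two chords of $d$ and the point $c$ span a convex pentagon. It tends to the corridor of $c$ and is empty. Once all guards are parked, it meets no heavy triangle of another door by (S2) and (S3). So by Observation~\ref{obs:free} we may assume that the pentagon is a union of three triangles of the skeleton.

The flip graph of a convex pentagon is a $5$-cycle, in which the two resting positions of $d$ are adjacent. We take the other four edges of this cycle. Each of these flips has $c$ as a corner of its quadrilateral, so it involves at most one chord and is cheap.

Finally, we return the guards to their resting positions in the same way as we parked them. Observation~\ref{obs:free} was used $O(N)$ times.
\end{proof}

By Proposition~\ref{prop:logic}(i), Lemma~\ref{lem:toggle}, and a last application of Observation~\ref{obs:free}, the skeletons of $\Tin$ and $\Ttar$ are connected by $O(N^4)$ cheap flips. Together with Lemma~\ref{lem:cheap}, this proves Proposition~\ref{prop:upper}.

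\subsection{Unsatisfiable Formulas}

\begin{proposition}\label{prop:lower}
If $\varphi$ is unsatisfiable, then every flip sequence from $\Tin$ to $\Ttar$ has length at least $L^2$.
\end{proposition}

Here we have to deal with arbitrary triangulations of $S$. A \emph{pair} of a door $d$ consists of a chain edge $e$ of $a_d$ and a chain edge $f$ of $b_d$. A flip is \emph{direct} for this pair if $e$ and $f$ are sides of its quadrilateral. We fix one pair for every door and use these pairs to read off a configuration from any triangulation.

The edge $e$ is always present. Let $H_e$ be the open half-plane bounded by its line that does not contain the rest of its chain, and let $\Delta_e$ be the triangle incident to $e$ on this side. By (O2) and (S1), the third corner of $\Delta_e$ is a key of $d$ or lies on the other side of $\ell_d$. In the first case, let the \emph{marker} $m_e$ be this key. In the second case, let $m_e$ be the midpoint of $\Delta_e\cap\ell_d$, which is an interior point of $\Delta_e$. Define $H_f$, $\Delta_f$, and $m_f$ analogously.

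We give $d$ the state $1$ if $m_e$ comes after $m_f$ along $\ell_d$, the state $0$ if it comes before $m_f$, and the state $\ast$ if $m_e=m_f$. The last case occurs only if both markers are the same key. Regardless of the chosen pairs, $\Tin$ yields the initial configuration and $\Ttar$ yields the target configuration.

\begin{lemma}\label{lem:R1}
A flip that changes the state of $d$ from $0$ to $1$, or from $1$ to $0$, is direct for the pair of $d$.
\end{lemma}

\begin{proof}
Let $Q$ be the quadrilateral of the flip. If the flip destroys both $\Delta_e$ and $\Delta_f$, then it is direct, since $e$ and $f$ themselves are never flipped.

Otherwise, by symmetry, it destroys $\Delta_e$ and leaves $\Delta_f$ unchanged. The old and the new marker of $e$ both lie in $Q$, and $m_f$ lies strictly between them. As $Q$ is convex, $m_f$ is a point of $Q$ that is not a corner. But $m_f$ is a point of $S$ or an interior point of $\Delta_f$, and both are impossible.
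\end{proof}

\begin{lemma}\label{lem:R2}
A door in state $\ast$ has a usable key.
\end{lemma}

\begin{proof}
If $d$ has state $\ast$, then the triangulation contains an edge $h$ from a key $c$ of $d$ to the chain of $a_d$. Let $g$ be a guard of $c$, and let $(e,f)$ be the pair of $g$.

By (S2), the segment $ca_d$ crosses the threshold of $g$. Its endpoints are neither posts nor keys of $g$. They cannot both lie on the same side of $\ell_g$: by (S1), they would then both lie outside $H(a_g)$ or both outside $H(b_g)$, whereas the interior of the threshold lies in both half-planes. So by (O1) and (O2), the edge $h$ has one endpoint $q$ on the side of $a_g$, which lies outside the closure of $H_e$. Its other endpoint $q'$ is on the side of $b_g$ and lies in $H_e$.

Let $\lambda$ be the line through $h$. Let $\sigma$ be the open segment from the midpoint of $e$ to $m_e$. It lies in $H_e$ and on the same side of $\ell_g$ as $a_g$. The part of $\lambda$ beyond $q$ is outside $H_e$, and the part beyond $q'$ is on the other side of $\ell_g$. So $\sigma$ could meet $\lambda$ only within $h$. This does not happen, because $\sigma$ lies in the interior of $\Delta_e$. Moreover, $\lambda$ meets $\ell_g$ in an interior point of the edge $h$, and this point is not a marker.

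Hence $m_e$ lies on the same side of $\lambda$ as $a_g$. By symmetry, $m_f$ lies on the same side as $b_g$. By (S2) and (O1), the door $g$ therefore has the state that $c$ requires.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Consider a flip sequence from $\Tin$ to $\Ttar$ of length less than $L^2$. Every door has $L^2$ pairs, and every flip is direct for at most one of them. So we can choose for each door a pair for which no flip of the sequence is direct. With respect to these pairs, the sequence yields a sequence of configurations from the initial to the target configuration. It satisfies (R1) by Lemma~\ref{lem:R1} and (R2) by Lemma~\ref{lem:R2}. By Proposition~\ref{prop:logic}(ii), $\varphi$ is satisfiable.
\end{proof}

\section{Hardness of Approximation and Happy Edges}\label{sec:hard}

It remains to choose the length of the chains.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
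Let $q=\lceil3/\varepsilon\rceil$ and $L=N^q$. The construction takes polynomial time. Each door contributes $2L+2$ chain points, four parking points, and at most two keys, so $N^{q+1}\le n\le10N^{q+1}$. Since $(q+1)\varepsilon\ge3+\varepsilon$, we obtain
\[ n^{1+\varepsilon}\ge N^{q+4+\varepsilon}\qquad\text{and}\qquad n^{2-\varepsilon}\le100N^{2q-1}. \]
By repeating clauses, we may assume that $N$ is large. If $\varphi$ is satisfiable, then the flip distance is $O(N^{q+4})$ by Proposition~\ref{prop:upper}, and thus at most $n^{1+\varepsilon}$. Otherwise it is at least $N^{2q}\ge n^{2-\varepsilon}$ by Proposition~\ref{prop:lower}.
\end{proof}

Applying Theorem~\ref{thm:main} with $\varepsilon/3$ shows that the algorithm of~\cite{HOS} is essentially optimal.

\begin{corollary}\label{cor:approx}
Unless $\mathrm{P}=\mathrm{NP}$, for no $\varepsilon>0$ can the flip distance between triangulations of $n$ points be approximated within a factor of $n^{1-\varepsilon}$ in polynomial time.
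\end{corollary}

In our instances, $\Tin$ and $\Ttar$ differ only within a single double chain. All the hardness thus lies in the question of whether happy edges should be flipped.

\begin{theorem}\label{thm:happy}
It is NP-hard to decide whether every shortest flip sequence between two given triangulations of a point set flips a happy edge.
\end{theorem}

\begin{proof}
We use the same instances with $L=N^5$ and $N$ large. Let $P$ be the polygon bounded by the two chains of $Z$ and the edges $a^-b^-$ and $a^+b^+$ of this door. All edges on the boundary of $P$ and outside $P$ are happy.

As in~\cite{HNU}, a triangulation of $P$ is a row of $2L$ triangles, $L$ of them based on each chain, and a flip swaps two neighbouring triangles that are based on different chains. In $\Tin$ all triangles of one chain come first, and in $\Ttar$ they come last. Hence the shortest flip sequence that preserves happy edges has length exactly $L^2$.

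If $\varphi$ is unsatisfiable, then this is a shortest flip sequence by Proposition~\ref{prop:lower}. If $\varphi$ is satisfiable, then the flip distance is $O(N^9)<L^2$, so every shortest flip sequence flips a happy edge.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have raised the hardness of approximating the flip distance between triangulations of point sets from a constant to $n^{1-\varepsilon}$, which matches the known $O(n)$-approximation up to a factor of $n^{\varepsilon}$. The gap comes from the two ways of resolving a double chain: by one direct flip for each pair of chain edges, or by parking the obstructions and using a key. We close with three questions.
\begin{enumerate}
\item Is there a constant-factor approximation for triangulations of simple polygons? Our corridors cross each other and run between the chains of other doors, which seems hard to achieve with a connected boundary.
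\item Does Theorem~\ref{thm:main} hold for points on a grid of polynomial size? Our coordinates have polynomially many bits.
\item How well can the flip distance between plane spanning trees in general position be approximated? Also for trees, it can be necessary to flip happy edges~\cite{ADKRV}.
\end{enumerate}

\appendix

\section{Proof of Lemma~\ref{lem:layout}}

We add centers and axes in steps, each with one free rational parameter. In every step, each unwanted incidence rules out at most one value of the parameter. So polynomially many candidates suffice. Every object depends on a bounded number of parameters and therefore has polynomial bit size.

\subparagraph*{Freeze, clause, and value doors.}
Let $p_F$ be the origin $O$, let $\ell_F$ be the $y$-axis, and let $p_{M_j}=(0,j^2)$. For $j=1,\ldots,m$ in turn, we choose
\begin{itemize}
\item two distinct lines $\ell_{K_j}$ and $\ell_{M_j}$ through $p_{M_j}$,
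\item a point $p_{Y_j}\in\ell_{M_j}$ with $-2<x<-1$, and
\item a line $\ell_{R_j}\neq\ell_{M_j}$ through $p_{Y_j}$.
\end{itemize}
All three lines have slope within $1/(100m)$ of $-j$, so they are close to the line $y=j^2-jx$. Hence none of them contains $O$, and lines of different clauses $i$ and $j$ cross near $x=i+j$, in particular at $x>2$.

We assign the occurrences $o_{j,1},o_{j,2},o_{j,3}$ to $\ell_{K_j},\ell_{M_j},\ell_{R_j}$, respectively, and put the center of $X_{o,o'}$ at the crossing of the lines of $o$ and $o'$. The axis of a value door is the line through its center and $O$.

As the slope of a new clause axis varies, this line rotates about a fixed point, and each new crossing moves injectively along an older clause axis. So the new line can avoid all other old centers, and the new centers can avoid all other old axes. The same holds for $p_{Y_j}$ as it moves along $\ell_{M_j}$. Two new crossings are not collinear with $O$, since the new line misses $O$. It follows that the axes of the value doors are distinct and contain no unwanted centers.

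Afterwards, we place $p_{K_j}$ and $p_{R_j}$ on their axes with $0<x<2$ and on no other axis. For each clause door, the first key gets the right ray and the second key gets the left ray.

\subparagraph*{Test doors and the goal door.}
Let $\ell_Z$ be a line through $O$ and through no other center so far, whose slope is larger than the slopes of all axes of value doors.

For each $C\in\{K_1,R_1,\ldots,K_m,R_m\}$ in turn, we place the centers of $V_0=V_0^C$ and $V_1=V_1^C$ high up on the $y$-axis. The axis of $V_s$ is the line through $p_{V_s}$ and $p_C$, and $p_{W_s}$ is its intersection with $\ell_Z$. If $p_{V_s}$ is high enough, then the ray from $p_{V_s}$ through $p_C$ is nearly vertical and points downwards, so it contains $p_{W_s}$. The axis of $W_s$ is the line through $p_{W_s}$ and $p_{V_{1-s}}$.

We first choose $p_{V_0}$. As it varies, $\ell_{V_0}$ rotates about $p_C$, while $p_{V_0}$ and $p_{W_0}$ move injectively along $\ell_F$ and $\ell_Z$. Then we choose $p_{V_1}$. As it varies, $\ell_{V_1}$, $\ell_{W_0}$, and $\ell_{W_1}$ rotate injectively about $p_C$, $p_{W_0}$, and $p_{V_0}$, while $p_{V_1}$ and $p_{W_1}$ move injectively along $\ell_F$ and $\ell_Z$. So all unwanted incidences between a moving and a fixed object can be avoided. Among the moving objects, we have $p_{V_1}\notin\ell_{W_1}$ because this line meets $\ell_F$ only in $p_{V_0}$. Likewise, $p_{W_1}\notin\ell_{W_0}$.

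Finally, we place $p_Z$ on $\ell_Z$, on no other axis, and such that all its guards lie on one side of it. All guards of $F$ lie on the positive $y$-axis. This proves (i).

\subparagraph*{Double wedges.}
Every door $g\notin\{F,Z\}$ is required to have state $0$ by exactly one key and state $1$ by exactly one key. The two corresponding axes and $\ell_g$ are three distinct lines through $p_g$. We take a line between the first two, within the double wedge that does not contain $\ell_g$. For $g=F$, we take a line whose slope is smaller than that of $\ell_Z$ and larger than those of the axes of all value doors. The door $Z$ is not a guard, so any line other than $\ell_Z$ will do. This proves (ii).\qed

\section{Proof of Lemma~\ref{lem:sites}}

Let $u_d$ be a vector in the positive direction of $\ell_d$, and let $\tau_d$ be a direction vector of the line from Lemma~\ref{lem:layout}(ii). For a direction $v$, the sign of $\det(v,\tau_g)\det(v,u_g)$ distinguishes the two double wedges at $p_g$. By replacing $\tau_g$ with $-\tau_g$ if necessary, we make this sign positive for the axes of doors that require $g=1$, and negative for those that require $g=0$.

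\subparagraph*{Placing the sites.}
Let $\delta>0$ be small. Throughout this proof, the arrangement is fixed and asymptotic notation refers to $\delta\to0$. Each door $d$ gets a width $w_d$ as follows.

\begin{center}
\begin{tabular}{l|cccccc}
$d$ & $X_{o,o'},\,Y_j,\,W^C_s$ & $M_j$ & $K_j,\,R_j$ & $V^C_s$ & $F$ & $Z$\\ \hline
$w_d$ & $\delta^6$ & $\delta^7$ & $\delta^8$ & $\delta^9$ & $\delta^{10}$ & $\delta^{11}$
\end{tabular}
\end{center}

The posts are $a_d=p_d+w_d\tau_d$ and $b_d=p_d-w_d\tau_d$. The parking points are $p_d\pm\delta^5u_d\pm2w_d\tau_d$. The half-plane of a post is the one that contains $p_d$, and its boundary depends on the type of the door.
\begin{itemize}
\item The doors of width $\delta^6$ are called \emph{wide}. A wide door $d$ has a single key with a single guard $g$. We place this key at $p_g+\delta^5(p_g-p_d)$. The boundaries of $H(a_d)$ and $H(b_d)$ both pass through the point $p_g+2\delta^5(p_g-p_d)$.
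\item For every other door $d$, we place each key on its ray, beyond all its guards and on no other axis, at a position independent of $\delta$. The boundaries of $H(a_d)$ and $H(b_d)$ are parallel to $\ell_d$. By the two tables, $w_d=o(w_g)$ for every guard $g$ of such a door.
\end{itemize}

\subparagraph*{Property (S1).}
The keys of $d$ lie in both half-planes of $d$. Within the bounded region that contains all sites, the two boundaries stay within distance $O(w_d)=O(\delta^6)$ of $\ell_d$. So (S1) holds for every site whose distance from $\ell_d$ is $\omega(w_d)$.

As the axes are distinct, Lemma~\ref{lem:layout}(i) shows that all sites have distance $\Omega(\delta^5)$ from $\ell_d$, apart from the sites of $d$ itself and the posts of its guards. For the posts and parking points of $d$, the claim is immediate from their coordinates. The posts of a guard $g$ have distance $\Theta(w_g)$ from $\ell_d$. If $d$ is not wide, then this is $\omega(w_d)$. If $d$ is wide, then $w_g\ge\delta^{10}$, while near $p_g$ the two boundaries are within distance $O(\delta^5w_d)=O(\delta^{11})$ of $\ell_d$. So (S1) holds in this case as well.

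\subparagraph*{Property (S2).}
The corridor of a key $c$ of $d$ lies within distance $O(\delta^6)$ of the segment $p_dc$, and all thresholds have length $O(\delta^6)$. If $g\neq d$ is not a guard of $c$, then $p_g$ has distance $\Omega(1)$ from this segment, so its threshold misses the corridor.

If $g$ is a guard of $c$, then $p_g$ lies on this segment, at distance $\Omega(\delta^5)$ from both ends. By (S1), the posts of $g$ lie outside the corridor. So the threshold of $g$ crosses $ca_d$ and $cb_d$. The directions of these two segments tend to the direction $v$ of $\ell_d$. Hence $a_g$ is ahead of their lines exactly if $\det(v,\tau_g)$ and $\det(v,u_g)$ have the same sign, that is, if $c$ requires $g=1$.

\subparagraph*{Property (S3).}
Discs of radius $O(\delta^5)$ around the centers are pairwise disjoint. Let $s=1$, the other case being symmetric. Set
\[ r=p_g+\delta^5u_g-2w_g\tau_g\qquad\text{and}\qquad r'=p_g-\delta^5u_g+2w_g\tau_g .\]
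Then $r\in H(a_g)$ and $r'\in H(b_g)$ by (S1), and $r$ is ahead of the line $a_gb_g$ while $r'$ is not.

The triangles $a_gb_gr$ and $a_gb_gr'$ do not contain the other two parking points of $g$. The only further sites at distance $o(1)$ from $p_g$ are keys of wide doors. These have distance $\Omega(\delta^5)$ from $\ell_g$, so they lie outside the triangles as well.

Let $c$ be a key of $d$ that requires $g=1$. By (S2), one of the lines $ca_d$ and $cb_d$ separates $a_g$ from the corridor, and $a_g$ is ahead of it. This line passes within distance $O(\delta^6)$ of $p_g$, and its direction tends to that of $\ell_d$, which is not parallel to $u_g$. So $r$ is ahead of it too, and the segment $a_gr$ misses the corridor. The same argument applies to $b_gr'$.

\subparagraph*{General position and bit size.}
The properties (S1)--(S3) follow from the signs of polynomially many polynomials in $\delta$, which have bounded degree and coefficients of polynomial bit size. Hence a value of $\delta$ with polynomially many bits suffices.

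Apart from the keys lying on their axes and the posts lying on the boundaries of their half-planes, all conditions are strict. They therefore survive, up to a bound with polynomially many bits, if we move keys along their axes and move the other sites arbitrarily, translating each half-plane with its post. We move the sites one at a time off all lines spanned by two other sites. For a key this is possible because its axis contains at most one other site. This establishes general position.\qed

\end{document}
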